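# Learned Factorizations: Instance-Optimal Release of Linear and Marginal Queries under Differential Privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A factorization mechanism answers a workload $W$ over a universe $\mathcal U$ with error governed by $\gamma_2(W)$, however simple the data may be. We show that it is enough to pay for the records that are present. Let $W_D$ consist of the columns of $W$ that occur in the dataset $D$. We give one $(\varepsilon,\delta)$-differentially private mechanism whose maximum error on every dataset is $\tilde O(\sqrt{\log|\mathcal U|}\,(1+\gamma_2(W_D))/\varepsilon)$. It runs in time polynomial in the sizes of $W$ and $D$. For constant $\varepsilon$ its error is optimal up to polylogarithmic factors *on every workload and every dataset*, even against a mechanism that is given $D$ in advance and need only be accurate on subsets of $D$.

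The mechanism privately learns a factorization from the data. The same method handles arbitrary workloads of queries on at most $k$ attributes each, without enumerating the universe. In time polynomial in the size of the query tables, it achieves weighted squared error within a factor $2^{O(k)}\,\mathrm{polylog}$ of the best factorization mechanism.

## 1 Introduction

This paper is about releasing counts under differential privacy when the data is simpler than the universe it comes from. Think of a survey that records age, years of schooling, years of employment and pension status, and of an agency that wants to publish tables of these attributes. Most combinations of values never occur, and the attributes are strongly dependent. An agency that knew the dependencies could take fewer measurements and add less noise. But the list of records that occur is itself sensitive.

The standard tools for such tables are factorization mechanisms [LMH+15, ENU20]. They measure a set of strategy queries with Gaussian noise and recover the workload by a linear map. Lebeda, Nikolov and Tang [LNT26], following Xiao et al. [XHZK23], gave efficient and exactly optimal factorizations for marginals. They extended these to product queries and, up to lower order terms, to range queries.

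Two limitations remain. First, the noise is calibrated to every record that *could* occur. Data-dependent methods such as DAWA [LHMW14] and AIM [MMSM22] often do better in practice, but they have no general optimality guarantee. Second, the explicit factorizations rely on symmetry. For other workloads, the general way to find the optimum is a semidefinite program whose size is exponential in the number of attributes. We remove each limitation at the price of polylogarithmic factors.

### 1.1 Problem Setup

A dataset $D$ is a multiset of points from a finite universe $\mathcal U$, where $|\mathcal U|\ge2$. Neighboring datasets differ by adding or removing one point. A workload $Q$ is a finite set of functions $q:\mathcal U\to[-1,1]$, with answers $q(D)=\sum_{x\in D}q(x)$. Its matrix is $W=(q(x))_{q\in Q,x\in\mathcal U}$. We write $W_D$ for the $|Q|\times|D|$ matrix that has one column of $W$ for each data point.

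Let $\|\cdot\|_{2\to\infty}$ and $\|\cdot\|_{1\to2}$ be the largest Euclidean norms of a row and of a column. The factorization norms are
$$\gamma_2(A)=\min_{LR=A}\|L\|_{2\to\infty}\|R\|_{1\to2},\qquad \gamma_F(A)=\min_{LR=A}\|L\|_F\|R\|_{1\to2}.$$
We consider the maximum error $\max_q|\tilde q-q(D)|$ and the weighted error $(\sum_qp(q)(\tilde q-q(D))^2)^{1/2}$, for positive weights $p(q)$ summing to one. With $P=\operatorname{diag}(p)$, the best $\mu$-GDP factorization mechanism has root mean squared weighted error $\gamma_F(P^{1/2}W)/\mu$.

Our mechanisms take a public power of two $N\ge|D|$ and a failure probability $\beta\le1/2$. The bound $N$ is needed only for accuracy, so it can come from a noisy count. The notation $\tilde O$ hides powers of $\log(N|Q|/\beta\delta)$, but no dependence on $|\mathcal U|$.

A constant mechanism is perfect on one dataset, so an instance-specific benchmark must involve several datasets. We use
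$$\operatorname{opt}_{\varepsilon,\delta}(W,D)=\inf_{\mathcal M}\ \max_{D'\subseteq D}\ \mathbb E\|\mathcal M(D')-Q(D')\|_\infty ,$$
where $\mathcal M$ ranges over all $(\varepsilon,\delta)$-differentially private (DP) mechanisms. The competitor may have $D$ built in. It only has to protect which of these known records take part.

### 1.2 Our Contributions

**Instance optimality.** Our main result replaces $W$ by $W_D$.

**Theorem 1.1.** *For $\varepsilon\in(0,1]$ and $\delta\in(0,1/2)$, there is an $(\varepsilon,\delta)$-DP mechanism with running time $\operatorname{poly}(|\mathcal U|,|Q|,N)$ whose maximum error on every dataset $D$ is, with probability at least $1-\beta$,*
$$\tilde O\Big(\frac{\sqrt{\log|\mathcal U|}}{\varepsilon}\,\big(1+\gamma_2(W_D)\big)\Big).$$

Known discrepancy arguments give $\operatorname{opt}_{\varepsilon,\delta}(W,D)=\Omega(\gamma_2(W_D)/\log^2(2N))$ when $\delta\le\varepsilon/100$ (Theorem 5.1). So for constant $\varepsilon$, our error is
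$$\tilde O\big(\sqrt{\log|\mathcal U|}\big)\cdot\big(1+\operatorname{opt}_{\varepsilon,\delta}(W,D)\big)\qquad\text{for all }W\text{ and }D.$$
The same holds for every $\varepsilon$ if each record of $D$ occurs at least $1/\varepsilon$ times. Some power of $\log|\mathcal U|$ is unavoidable (Section 5.2).

We have $\gamma_2(W_D)\le\gamma_2(W)$ and $\gamma_2(W_D)\le\sqrt{\operatorname{rank}W_D}\le\sqrt{|D|}$ [LMSS07]. Up to logarithms, the mechanism therefore matches both the best factorization mechanism and private multiplicative weights [HR10]. It can be far better than both. In these examples $\varepsilon$ is constant, and the mechanism is not told about the structure.

- If $D$ has $r$ distinct records, every workload has error $\tilde O(\sqrt{r\log|\mathcal U|})$.
- Suppose binary records lie in an affine subspace of $\mathbb R^d$ of dimension $r$. For $k$-way marginals, $\operatorname{rank}W_D\le\binom{r+k}{k}$. For fixed $k$ the error is $\tilde O(\sqrt d\,r^{k/2})$, while the optimal factorization has error $\Theta(d^{k/2})$.
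- Suppose the records form a chain in the coordinatewise order on $[m]^d$. Every $d$-dimensional prefix query selects a prefix of the chain, so $\gamma_2(W_D)=O(\log 2N)$. The error is polynomial in $d$, $\log m$ and $\log N$, while $\gamma_2(W)=(\Theta(\log m))^d$.

**Arbitrary workloads of low-order queries.** Assuming one-way functions, no mechanism can achieve Theorem 1.1 for all workloads in time $\operatorname{poly}(\log|\mathcal U|,|Q|,N)$ [Ull13]. For queries on few attributes, however, we can compete with the best factorization of $W$ without enumerating $\mathcal U$.

**Theorem 1.2.** *Let $\mathcal U$ be a product of finite attribute domains. Suppose each query depends on at most $k$ attributes and is given by its table of values. Let $I$ be the total size of the tables. For $\mu\le1$, there is a $\mu$-GDP mechanism with running time $\operatorname{poly}(I,N)$ whose weighted error is, with probability at least $1-\beta$, at most*
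$$5^k\operatorname{polylog}(IN/\beta)\cdot\gamma_F(P^{1/2}W)/\mu .$$

The tables are arbitrary. They may describe selected cells of marginals, ranges, or comparisons between attributes, each with its own weight.

**Comparison with earlier work.** The optimality results of [NTZ16, BBNS19, ENU20, LNT26] concern the worst dataset for a given workload. Recent work treats queries that arrive online [NTU26, NT26], which is a different kind of adaptivity from ours.

Instance optimality in the dataset was studied by Asi and Duchi [AD20] and by Huang, Liang and Yi [HLY21]. The latter estimate means with a ratio of about the square root of the dimension, here $\sqrt{|Q|}$, against a more local benchmark. The idea of competing on subsets of the input comes from Dick et al. [DKSS23], who use large subsets and real-valued statistics. Noise adapted to the variances of the data appears in [ALNP24, DJY+24]. We know of no earlier mechanism for general workloads with error controlled by $\gamma_2(W_D)$.

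HDMM [MMHM23] and QuerySmasher [HXB+26] are scalable methods for broad classes of low-order workloads. As far as we know, neither has a polylogarithmic approximation guarantee for the class in Theorem 1.2.

Our mechanisms are biased, and their logarithmic factors are large. On worst-case data for symmetric workloads, the exact factorizations of [LNT26] remain better.

### 1.3 Technical Intuition

One cannot simply compute the best factorization of $W_D$ and use it, because the shape of the noise would reveal records. We learn an approximate factorization instead.

View the $n$ data points as vectors, normalized so that Euclidean error is average error. Suppose their factorization norm is $g$ and their lengths are at most $r$. Then a subspace of dimension $j\approx g^2/r^2$ captures most of their energy. Measuring this subspace costs error about $r\sqrt j\approx g$, at every scale $r$.

We find the subspace by applying the projection mechanism of Nikolov, Talwar and Zhang [NTZ16] to the second moment matrix. We then subtract the captured part, halve $r$, and repeat. Repeated shrinking of this kind is familiar from private preconditioning [KLSU19]. The key point is that learning fails only when $j$ is nearly $n$. At that moment the remaining energy $nr^2$ is already about $g^2$.

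This controls an average query. For maximum error, we release each residual query with error about the square root of *its own energy on $D$*, together with an error bar. The error bars publicly identify half of the queries as accurately answered. We then learn a new factorization for the other half.

**Organization.** Section 2 collects background. Section 3 gives the learning procedure and proves Theorem 1.2. Section 4 proves Theorem 1.1. Section 5 contains the lower bounds.

## 2 Preliminaries

Running times refer to real arithmetic, with convex quadratic programming and eigendecomposition treated as polynomial-time operations. Sums over multisets respect multiplicity, and unmarked vector norms are Euclidean.

### 2.1 Low-Rank Approximation

**Lemma 2.1.** *For every integer $j\ge0$, the matrix $LR$ is within Frobenius distance $\|L\|_F\|R\|_F/\sqrt{j+1}$ of a matrix of rank at most $j$.*

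*Proof.* The singular values $s_1\ge s_2\ge\cdots$ of $LR$ have sum $S\le\|L\|_F\|R\|_F$. Hence $\sum_{i>j}s_i^2\le s_{j+1}S\le S^2/(j+1)$. ∎

### 2.2 Differential Privacy

A mechanism is $(\varepsilon,\delta)$-DP if its output laws $\mathsf P,\mathsf P'$ on any neighbors satisfy $\mathsf P(S)\le e^\varepsilon\mathsf P'(S)+\delta$ for all events $S$.

A *Gaussian measurement with multiplier $\sigma$* adds independent Gaussian noise to each coordinate of a statistic, with standard deviation $\sigma$ times a bound on its Euclidean sensitivity. An adaptive sequence of at most $t$ such measurements satisfies $(\sqrt t/\sigma)$-Gaussian differential privacy (GDP) [DRS22].

Section 4 uses moment accounting [ACG+16], in a form equivalent up to constants to truncated concentrated privacy [BDRS18]. Fix $\omega\ge1$. A mechanism has *cost $\rho$* if, for all ordered pairs of neighbors,
$$\mathbb E_{\mathsf P}\big[(d\mathsf P/d\mathsf P')^\lambda\big]\le e^{\rho\lambda^2}\qquad(1\le\lambda\le\omega).$$
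Costs add under adaptive composition. A Gaussian measurement has cost $1/\sigma^2$, since its moment is at most $e^{\lambda(\lambda+1)/2\sigma^2}$. By Markov's inequality at $\lambda=\omega$, cost $\rho$ implies $(\varepsilon,\delta)$-DP when
$$\omega=\frac{2\ln(1/\delta)}{\varepsilon},\qquad \rho=\frac{\varepsilon^2}{4\ln(1/\delta)}.\tag{1}$$

### 2.3 The Projection Mechanism

Let $(y_i)_{i\in\mathcal V}$ be a public finite list of vectors of norm at most one, and let $y$ be a sum of at most $n$ of them, with repetition allowed. The *projection mechanism with bound $n$* [NTZ16] returns the point $\tilde y$ of $n\cdot\operatorname{conv}(\{0\}\cup\{y_i\})$ closest to $y+Z$, where $Z$ is Gaussian noise.

**Lemma 2.2.** *Let $Z\sim\mathcal N(0,\sigma^2I)$, let $\beta_0\in(0,1)$, and suppose*
$$\tau\ge\sigma\sqrt{8\ln(2|\mathcal V|/\beta_0)}.\tag{2}$$
*Each of the following holds with probability at least $1-\beta_0$:*

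*(a) $\|LZ\|\le\tau\|L\|_F$, for any fixed matrix $L$;*

*(b) $\|\tilde y-y\|^2\le n\tau$.*

*Proof.* For (a), assume $L\ne0$. Jensen's inequality in the singular basis gives $\mathbb E\exp(\|LZ\|^2/(4\sigma^2\|L\|_F^2))\le\sqrt2$. Now apply Markov's inequality.

For (b), the optimality condition for the projection gives
$$\|\tilde y-y\|^2\le\langle Z,\tilde y-y\rangle\le2n\max_i|\langle Z,y_i\rangle|.$$
The maximum exceeds $\tau/2$ with probability at most $2|\mathcal V|e^{-\tau^2/8\sigma^2}\le\beta_0$. ∎

## 3 Learning a Factorization from the Data

### 3.1 One Pass

Our basic procedure factorizes most of a private multiset $C$ of *items*. Each possible item $i\in\mathcal V$ has a public vector $v_i$ of norm at most one. The noise levels will be specified when we use the procedure.

> **Algorithm 1: one pass.** The public parameters are $n$, an integer $K\ge1$, and a tolerance $\tau$. Put
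> $$\Delta=\frac{n}{64K^2},\qquad J=\frac{\Delta^2}{n\tau}=\frac{n}{2^{12}K^4\tau}.$$
> Start with $X=\mathcal V$, $e_i=v_i$, $r=1$, an empty matrix $L$, and empty vectors $\phi_i$. Repeat $K$ times:
>
> 1. Let $M=r^{-2}\sum_{i\in C,\,i\in X}e_ie_i^{\mathsf T}$. Estimate it by $\tilde M$, using the projection mechanism with bound $n$ and the list $(r^{-2}e_ie_i^{\mathsf T})_{i\in X}$. Estimate $\operatorname{tr}M$ by $\tilde t$, using Gaussian noise.
> 2. Let $\Pi_j$ project onto the top $j$ eigenvectors of $\tilde M$, with $\Pi_j=I$ if $j$ exceeds the dimension. Find the least integer $0\le j\le J-1$ with $\tilde t-\operatorname{tr}(\Pi_j\tilde M)\le4\Delta$. If there is none, stop.
> 3. Append the columns $\sqrt K\,r\,\Pi_j$ to $L$. For $i\in X$, append $\Pi_je_i/(\sqrt K\,r)$ to $\phi_i$, and then replace $e_i$ by $(I-\Pi_j)e_i$.
> 4. Halve $r$. Delete from $X$ every $i$ with $\|e_i\|>r$.

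We call the items in the final set $X$ *kept*. Whatever the noise, they satisfy
$$v_i=L\phi_i+e_i,\qquad\|\phi_i\|\le1,\qquad\|e_i\|\le r.\tag{3}$$
All of these objects are functions of the noisy measurements and public information.

**Lemma 3.1.** *Suppose that $|C|\le n$ and $J\ge2$, and that all estimates satisfy $\|\tilde M-M\|_F^2\le n\tau$ and $|\tilde t-\operatorname{tr}M|\le\Delta$. Suppose also that, for every integer $0\le j\le J-1$, the matrix $(v_i)_{i\in C}$ is within Frobenius distance $g\sqrt{n/(j+1)}$ of a matrix of rank at most $j$. Then:*

*(a) at most $n/(2K)$ members of $C$ are not kept;*

*(b) $\|L\|_F^2\le32K^4g^2$;*

*(c) the final radius satisfies $nr^2\le2^{18}K^6\tau g^2$ or $r=2^{-K}$.*

*Proof.* In each iteration, every orthogonal projection $\Pi$ of rank at most $J$ satisfies
$$\big|\tilde t-\operatorname{tr}(\Pi\tilde M)-\operatorname{tr}((I-\Pi)M)\big|\le\Delta+\sqrt{Jn\tau}=2\Delta.\tag{4}$$
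An accepted projection therefore has $\operatorname{tr}((I-\Pi_j)M)\le6\Delta$. Each member of $C$ deleted in step 4 contributes more than $1/4$ to this trace. So at most $24K\Delta\le n/(2K)$ members are deleted in total, which proves (a).

At the start of an iteration, the vectors $e_i$ for $i\in X$ are the images of the $v_i$ under one common product of orthogonal projections. Applying a contraction and deleting columns both preserve the low-rank hypothesis. Put $j^*=\lfloor32K^2g^2/r^2\rfloor$. If $j^*\le J-1$, there is thus a projection $\Pi^*$ of rank at most $j^*$ with
$$\operatorname{tr}((I-\Pi^*)M)\le\frac{g^2n}{r^2(j^*+1)}\le2\Delta .$$
Since $\tilde M$ is positive semidefinite, $\operatorname{tr}(\Pi_{j^*}\tilde M)\ge\operatorname{tr}(\Pi^*\tilde M)$. By (4), $j^*$ passes the test in step 2.

Any accepted $j$ is therefore at most $j^*$, and this is also true when $j^*>J-1$. Each iteration adds at most $Kr^2j^*\le32K^3g^2$ to $\|L\|_F^2$, which proves (b).

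If the algorithm stops in step 2, then $32K^2g^2/r^2\ge j^*>J-1\ge J/2$. Substituting the value of $J$ gives $nr^2\le2^{18}K^6\tau g^2$. Otherwise all $K$ iterations finish and $r=2^{-K}$. ∎

### 3.2 Estimating Workloads with Weighted Error

We work in a setting that also covers high-dimensional workloads. Split Euclidean space into $B$ orthogonal coordinate blocks. A record $x$ has a vector $v_x=\sum_{b=1}^Bv_{x,b}$. Its *part* $v_{x,b}$ lies in block $b$, has norm at most one, and comes from a public list for that block. Let $\mathcal V$ be the disjoint union of these lists. It may be much smaller than $\mathcal U$.

A *block factorization of value $g$ on $D$* consists of matrices $L_b$ and vectors $\psi_{x,b}$ such that, for all $x\in D$,
$$v_{x,b}=L_b\psi_{x,b},\qquad\sum_b\|\psi_{x,b}\|^2\le1,\qquad\sum_b\|L_b\|_F^2\le g^2 .$$
The algorithm is not given this factorization or its value. For $\mu\le1$, set
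$$K=\lceil\log_2(NB)\rceil+1,\qquad\sigma=2K^{3/2}/\mu,\qquad\beta_0=\beta/(4K^3),$$
and define $\tau$ by equality in (2). All Gaussian measurements have multiplier $\sigma$.

> **Algorithm 2: estimating $\sum_{x\in D}v_x$.** Initially all parts of all data points are *pending*, and the estimate is zero. For $n=2^{K-1},2^{K-2},\dots,1$, do the following.
>
> Place each data point with a pending part in the class $w\in\{1,2,4,\dots,2^{\lceil\log_2B\rceil}\}$ for which its number of pending parts lies in $(w/2,w]$. Let $C_w$ be the multiset of pending parts in class $w$. Then, for each $w$:
>
> 1. If $n<2^{13}K^4w\tau$, discard the parts in $C_w$.
> 2. Otherwise run Algorithm 1 on $C_w$ with parameters $n,K$ and tolerance $\sqrt w\,\tau$, choosing each eigenvector within one block. Over the kept members of $C_w$, estimate $\sum\phi_i$ by a Gaussian measurement $\tilde\phi$, and $\sum e_i/r$ by the output $\tilde e$ of the projection mechanism with bound $n$. Add $L\tilde\phi+r\tilde e$ to the estimate.
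>
> Discarded and kept parts cease to be pending. The sensitivity bound used is $w$ for the traces and $\sqrt w$ for all other measurements.

**Lemma 3.2.** *Algorithm 2 is well defined and satisfies $\mu$-GDP.*

*Proof.* Inductively, each $e_i$ stays in the block of $v_i$. Indeed, $\tilde M$ is a combination of the matrices $e_ie_i^{\mathsf T}$. It is therefore block diagonal, and has an eigenbasis of the required kind. It follows that items from different blocks have orthogonal $e_i$, orthogonal $\phi_i$, and orthogonal $e_ie_i^{\mathsf T}$.

Given the previous measurements, the class and pending parts of a data point depend only on its own record. A point contributes at most $w$ items to $C_w$, all from different blocks. This justifies the sensitivity bounds. There are at most $K^2$ passes and at most $K^2(2K+2)\le4K^3$ measurements, so composition gives $\mu$-GDP. ∎

**Lemma 3.3.** *If $D$ has a block factorization of value $g$, then with probability at least $1-\beta$, the Euclidean error of Algorithm 2 is*
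$$O\Big(K^8(1+g)\sqrt{\log(2|\mathcal V|/\beta)}\,/\mu\Big).$$

*Proof.* We apply Lemma 2.2 to each measurement, conditionally on the earlier ones. The total failure probability is at most $\beta$. Assume that no failure occurs.

We show inductively that at most $n$ parts are pending at the start of level $n$. This holds at the first level. If it holds at level $n$, then class $w$ contains at most $2n/w$ data points.

If the class is discarded, it has $O(K^4\tau)$ points. The pending parts of one point sum to a vector of norm at most $g$. So the error from discarding is $O(K^4\tau g)$.

Otherwise the pass has $J\ge2$. Its matrix estimates have squared error at most $n\sqrt w\,\tau$, and its trace estimates have error at most $w\tau\le\Delta$. The matrix of the items in $C_w$ equals $\operatorname{diag}(L_b)$ times a matrix of squared Frobenius norm at most $2n/w$. By Lemma 2.1, Lemma 3.1 applies with $g_w=g\sqrt{2/w}$ and $\tau_w=\sqrt w\,\tau$. By (3), the error on the kept parts is at most
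$$\tau_w\|L\|_F+r\sqrt{n\tau_w}=O(K^3g_w\tau_w+1)=O(K^3g\tau+1).$$
The term $1$ covers the case $r=2^{-K}$, since $\tau_w\le n\le2^K$.

Each of the at most $K$ classes leaves at most $n/(2K)$ parts pending, which completes the induction. Nothing is pending after the last level. Summing over levels and classes gives error $O(K^6\tau(1+g))$. Finally, $\tau=O(K^2\sqrt{\log(2|\mathcal V|/\beta)}/\mu)$. ∎

Taking one block, with $v_x=(\sqrt{p(q)}\,q(x))_{q\in Q}$, gives the weighted form of our main result.

**Theorem 3.4.** *For $\mu\le1$, there is a $\mu$-GDP mechanism with running time $\operatorname{poly}(|\mathcal U|,|Q|,N)$ whose weighted error on every $D$ is, with probability at least $1-\beta$,*
$$O\Big(\log^8(2N)\sqrt{\log(|\mathcal U|/\beta)}\,\big(1+\gamma_F(P^{1/2}W_D)\big)/\mu\Big).$$

### 3.3 Estimating Arbitrary Workloads of Low-Order Queries

Let $\mathcal U=\prod_{j=1}^d\{0,\dots,m_j-1\}$ with every $m_j\ge2$. Suppose $q$ depends only on the attributes in $S_q$, where $|S_q|\le k$. In this subsection we absorb the factor $\sqrt{p(q)}$ into $q$, and write $\gamma$ for $\gamma_F(P^{1/2}W)$.

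As in [XHZK23, HXB+26], we split queries into components indexed by sets of attributes. Let $x^A$ be $x$ with all attributes outside $A$ set to zero. For $T\subseteq S_q$, define
$$q^T(x)=\sum_{A\subseteq T}(-1)^{|T\setminus A|}q(x^A).$$
This function depends only on the attributes in $T$, and Möbius inversion gives
$$q(x^A)=\sum_{T\subseteq A\cap S_q}q^T(x).\tag{5}$$
We use one block for each set $T$ contained in some $S_q$, with parts $v_{x,T}=(q^T(x))_{q:\,S_q\supseteq T}$.

**Lemma 3.5.** *These parts have a block factorization of value $12^{k/2}\gamma$ on all of $\mathcal U$.*

*Proof.* Take an optimal factorization $q(x)=\langle\ell_q,R(x)\rangle$, with $\|R(x)\|\le1$ and $\sum_q\|\ell_q\|^2=\gamma^2$. Fix $x$. For a uniformly random $A\subseteq[d]$ with indicator vector $a$, put
$$\chi_Y(A)=\prod_{j\in Y}(2a_j-1),\qquad\hat R_x(Y)=\mathbb E_A\big[R(x^A)\chi_Y(A)\big].$$
Parseval's identity gives $\sum_Y\|\hat R_x(Y)\|^2\le1$. Since $q(x^A)$ depends only on $A\cap S_q$,
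$$q(x^A)=\sum_{Y\subseteq S_q}\langle\ell_q,\hat R_x(Y)\rangle\,\chi_Y(A).$$
Comparing the coefficients of $\prod_{j\in T}a_j$ here and in (5), we get
$$q^T(x)=\sum_{T\subseteq Y\subseteq S_q}\big\langle2^{|T|}(-1)^{|Y\setminus T|}\ell_q,\ \hat R_x(Y)\big\rangle .$$

This factorizes block $T$ through the concatenation of the vectors $\hat R_x(Y)$ with $Y\supseteq T$ and $|Y|\le k$. Each $Y$ is used in at most $2^k$ blocks, so these right factors have total squared norm at most $2^k$. The left factors have total squared Frobenius norm
$$\sum_q\|\ell_q\|^2\sum_{T\subseteq Y\subseteq S_q}4^{|T|}\le6^k\gamma^2 .$$
Dividing the right factors by $2^{k/2}$ and multiplying the left factors by $2^{k/2}$ proves the lemma. ∎

*Proof of Theorem 1.2.* There are at most $I$ blocks, their total dimension is at most $I$, and $|\mathcal V|\le I^2$. All lists can be computed from the tables in polynomial time.

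We may assume the workload is nonzero. Rescale it so that the longest part has norm one. The value $g$ from Lemma 3.5 is then at least one, because that factorization covers all of $\mathcal U$. So $1+g\le2g$ in Lemma 3.3.

Run Algorithm 2, and answer each $q$ by adding the estimates of $q^T(D)$ over $T\subseteq S_q$. This last step increases the Euclidean error by a factor of at most $2^{k/2}$. Since $24^{k/2}\le5^k$, Lemmas 3.2, 3.3 and 3.5 give the theorem. The factorization in Lemma 3.5 is never computed. ∎

## 4 Upper Bounds for Maximum Error

Fix $0<\rho\le1$ and $\omega\ge1$. Throughout this section,
$$u=\ln(|\mathcal U|+1),\quad s=\max\{\omega,\sqrt{u/\rho}\},\quad K=\log_2N+1,\quad\Lambda=\log_2(2N|Q|/\beta).$$
We also set
$$\sigma=\frac{2\Lambda^{3/2}}{\sqrt\rho},\qquad\beta_0=\frac{\beta}{4\Lambda^3N^2|Q|},\qquad\kappa=K\Big(4+\ln\frac{4|Q|}{\beta_0}\Big)=O(\Lambda^2).$$
Let $\tau=C_0\Lambda^2s$, where the absolute constant $C_0$ is large enough that (2) holds for $\mathcal V=\mathcal U$, and that
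$$\tau\ge5\sigma\sqrt u,\qquad\tau\ge5\omega.\tag{6}$$

The accuracy statements below assume that every application of Lemma 2.2, and every selection bound (7), succeeds. Each fails with conditional probability at most $\beta_0$. We take a union bound at the end.

### 4.1 Estimating Queries of Small Energy

The *energy* of $f:\mathcal U\to[-1,1]$ is $f^2(D)=\sum_{x\in D}f(x)^2$. We need error that scales with the square root of the energy, even when the energy is much smaller than $|D|$. This is closely related to the relative-error release of counting queries by Ghazi et al. [GGK+25].

We give a self-contained construction. It combines multiplicative weights and the exponential mechanism [HR10, HLM12] with the second-order regret bound of [CMS07]. A data point is charged only for the queries that are selected, and is retired when its charge is large. That accounting idea comes from [GLM+10, KMS21, FZ21].

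Let $h_x$ be the multiplicity of $x$ in $D$.

> **Algorithm 3.** The public input is a family $F$ of at most $2|Q|$ functions $\mathcal U\to[-1,1]$, and a number $H\ge\tau$. Put $\theta=(H\tau)^{-1/2}$ and $\eta=\frac12\sqrt{\tau/H}$. Start with $c\equiv1$ on $\mathcal U$ and all estimates zero. For $n=N,N/2,\dots$, as long as $n\ge\tau$, run this *level*:
>
> 1. Put $T=\lceil nu/\tau\rceil$ and $\Gamma=2TH/n$. Let $\nu_1$ be uniform on $\mathcal U\cup\{\bot\}$ with total mass $n$.
> 2. For $t=1,\dots,T$:
>    - Let $a_t(x)=c(x)$ if $\sum_{t'<t}f_{t'}(x)^2\le\Gamma$, and $a_t(x)=0$ otherwise.
>    - Draw $f_t\in F\cup(-F)$ with probability proportional to $e^{\theta S_t(f)}$, where $S_t(f)=\sum_{x\in\mathcal U}a_t(x)f(x)(h_x-\nu_t(x))$.
>    - Obtain $\nu_{t+1}$ by multiplying $\nu_t(x)$ by $1+\eta a_t(x)f_t(x)$ for each $x\in\mathcal U$, and rescaling the whole measure to mass $n$.
> 3. Add $\frac1T\sum_t\sum_xa_t(x)f(x)\nu_t(x)$ to the estimate of each $f$. Replace $c$ by $c-\frac1T\sum_ta_t$.

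Note that $c$ always takes values in $[0,1]$. Since $n\ge\tau$ and $u\ge1$, we have $T\le2nu/\tau$. With (6), this gives $T\le N^2$.

**Lemma 4.1.** *Each level of Algorithm 3 has cost at most $1/\sigma^2$, with no assumption on the data.*

*Proof.* Consider neighbors that differ in a point $x$. The functions $a_t$ and $\nu_t$ are determined by the earlier draws. Given those draws, the two laws of $f_t$ satisfy
$$\frac{\mathsf P_t(f)}{\mathsf P'_t(f)}=e^{-z_t(f)}\,\mathbb E_{\mathsf P_t}e^{z_t},\qquad z_t(f)=\pm\theta a_t(x)f(x).$$

Fix $1\le\lambda\le\omega$, write $z=z_t$, and take expectations under $\mathsf P_t$. By (6), $|z|\le1/\tau\le1/(5\lambda)$. So $y=-\lambda z-5\lambda^2z^2$ satisfies $|y|\le2\lambda|z|\le1$. The inequality $e^y\le1+y+y^2$ for $|y|\le1$ gives
$$\mathbb Ee^{-\lambda z-5\lambda^2z^2}\le e^{-\lambda\mathbb Ez-\lambda^2\mathbb Ez^2},\qquad(\mathbb Ee^z)^\lambda\le e^{\lambda\mathbb Ez+\lambda\mathbb Ez^2}.$$
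The product of the right sides is at most one. Iterating conditional expectations,
$$\mathbb E_{\mathsf P}\Big[(d\mathsf P/d\mathsf P')^\lambda\exp\Big(-5\lambda^2\sum_tz_t(f_t)^2\Big)\Big]\le1.$$

On every transcript, the retirement rule ensures $\sum_tz_t(f_t)^2\le\theta^2(\Gamma+1)$. Also $\Gamma+1\le5Hu/\tau$. The cost is therefore at most $25u/\tau^2\le1/\sigma^2$. ∎

**Lemma 4.2.** *If every $f\in F$ has energy at most $H$, then every estimate of Algorithm 3 has error at most $\kappa\sqrt{H\tau}$.*

*Proof.* We claim that at the start of level $n$, at most $n$ data points lie in the support of $c$. This holds at first. A point remains in the support after a level only if its charge $\sum_tf_t(x)^2$ exceeds $\Gamma$. The charges of all data points sum to at most $TH$. So at most $TH/\Gamma=n/2$ points remain, which proves the claim.

Fix a level, and put $g_t=a_tf_t$, with $g_t(\bot)=0$. For any $x$, the product $\prod_t(1+\eta g_t(x))$ is at most the sum of these products over $\mathcal U\cup\{\bot\}$. That sum equals $e^u\prod_t(1+\frac\eta n\langle\nu_t,g_t\rangle)$. Since $y-y^2\le\ln(1+y)\le y$ for $|y|\le1/2$,
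$$\eta\sum_tg_t(x)-\eta^2\sum_tg_t(x)^2\le u+\frac\eta n\sum_t\langle\nu_t,g_t\rangle.$$
Sum this over the data points in the support of $c$, padded to exactly $n$ points with copies of $\bot$. Dividing by $\eta T$ gives
$$\frac1T\sum_tS_t(f_t)\le\frac{nu}{\eta T}+\eta H\le\frac52\sqrt{H\tau}.$$

By the definition of the sampling law, each draw satisfies
$$\max_{f\in F}|S_t(f)|\le S_t(f_t)+\theta^{-1}\ln(4|Q|/\beta_0)\tag{7}$$
except with probability $\beta_0$. Hence $|\frac1T\sum_tS_t(f)|\le(\frac52+\ln(4|Q|/\beta_0))\sqrt{H\tau}$ for all $f\in F$.

The difference between $f(D)$ and its estimate is the sum of the quantities $\frac1T\sum_tS_t(f)$ over at most $K$ levels, plus $\sum_{x\in D}c(x)f(x)$ for the final $c$. By the claim, the last term has absolute value at most $\tau\le\sqrt{H\tau}$. ∎

We now remove the need to know the energies.

**Lemma 4.3.** *Given at most $|Q|$ functions $f:\mathcal U\to[-1,1]$, we can release, at cost $K^2/\sigma^2$, estimates $\tilde f$ and error bars $b_f\ge\tau$ such that*
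$$|\tilde f-f(D)|\le b_f\le2\kappa\sqrt{\tau f^2(D)}+8\kappa^2\tau.$$

*Proof.* For $i=K-1,\dots,0$, put $H=2^i\cdot64\kappa^2\tau$. Run Algorithm 3 on the unfinished functions and their squares. If the estimated energy of $f$ exceeds $3H/8$, or if $i=0$, finish $f$ with its current estimate and with $b_f=\kappa\sqrt{H\tau}$. This uses at most $K^2$ levels.

Inductively, every unfinished $f$ has energy at most $H$. This holds at first because $H\ge N$. Since $f^4\le f^2$, Lemma 4.2 applies, and gives error at most $\kappa\sqrt{H\tau}\le H/8$. A function that stays unfinished thus has energy at most $H/2$, as the induction requires. A function that finishes has $H<4f^2(D)$ or $H=64\kappa^2\tau$. In either case the bound on $b_f$ follows. ∎

### 4.2 Estimating Arbitrary Workloads

We prove a bound that also applies when $W_D$ is only close to a matrix of small factorization norm. For the analysis, fix any decomposition $W_D=A+E$, and put
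$$g=1+\gamma_2(A)+\|E\|_{2\to\infty}/\sqrt\tau .$$

**Lemma 4.4.** *Let $Q'\subseteq Q$ be a public set of $m\ge1$ queries. At cost $2K^2/\sigma^2$, we can release vectors $\ell_q,\phi_x$ and functions $e_q$ that always satisfy*
$$q(x)=\langle\ell_q,\phi_x\rangle+e_q(x),\qquad\|\phi_x\|\le1\qquad(q\in Q',\ x\in\mathcal U),$$
*with the accuracy guarantees*
$$\frac1m\sum_{q\in Q'}\|\ell_q\|^2=O(K^5g^2),\qquad\frac1m\sum_{q\in Q'}e_q^2(D)=O(K^7\tau g^2).$$

*Proof.* Put $v_x=(q(x))_{q\in Q'}/\sqrt m$, and start with $\mathcal V=\mathcal U$. For $n=N,N/2,\dots$, as long as $n\ge2^{13}K^4\tau$, run Algorithm 1 on the data points in $\mathcal V$, and then remove the kept elements from $\mathcal V$. We use parameters $n,K,\tau$, sensitivity one, and multiplier $\sigma$. There are at most $2K^2$ measurements.

Let $C$ be any multiset of at most $n$ of the data points. Apply Lemma 2.1 to the corresponding submatrix of $A/\sqrt m$. It shows that $(v_x)_{x\in C}$ is within Frobenius distance
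$$\gamma_2(A)\sqrt{n/(j+1)}+\|E\|_{2\to\infty}$$
of a matrix of rank at most $j$. When $j+1\le J$ we have $n/(j+1)\ge\tau$, so this is at most $g\sqrt{n/(j+1)}$. Also $J\ge2$ and $\tau\le\Delta$. By induction, Lemma 3.1 applies to every pass, and at most $n/2$ data points remain after the pass with parameter $n$.

Concatenate the left factors of all passes into $L$. If $x$ was kept in some pass, use its $\phi_x$ and $e_x$ from that pass, padding $\phi_x$ with zeros. If it was never kept, put $\phi_x=0$ and $e_x=v_x$. Then $v_x=L\phi_x+e_x$ for all $x$, and $\|L\|_F^2\le32K^5g^2$. Fewer than $2^{13}K^4\tau$ data points are never kept, so
$$\sum_{x\in D}\|e_x\|^2\le K(2^{18}K^6\tau g^2+1)+2^{13}K^4\tau=O(K^7\tau g^2).$$
Let $\ell_q$ be $\sqrt m$ times row $q$ of $L$, and let $e_q(x)$ be $\sqrt m$ times coordinate $q$ of $e_x$. ∎

> **Algorithm 4: instance-optimal release.** Start with $Q'=Q$. While $Q'$ is nonempty:
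>
> 1. Apply Lemma 4.4 to $Q'$. Put $B_q=1+\|\ell_q\|$ and $f_q=e_q/B_q$, so that $|f_q|\le1$ on $\mathcal U$.
> 2. Release $\tilde\phi=\sum_{x\in D}\phi_x+Z$, where $Z\sim\mathcal N(0,\sigma^2I)$.
> 3. Apply Lemma 4.3 to the functions $f_q$. Put $\tilde q=\langle\ell_q,\tilde\phi\rangle+B_q\tilde f_q$ and $\alpha_q=2B_qb_{f_q}$.
> 4. Output $(\tilde q,\alpha_q)$ for the $\lceil|Q'|/2\rceil$ queries with the smallest $\alpha_q$, and remove them from $Q'$.

**Theorem 4.5.** *Algorithm 4 has cost $\rho$ and runs in time $\operatorname{poly}(|\mathcal U|,|Q|,N)$. For every $D$ with $|D|\le N$, with probability at least $1-\beta$, all $q\in Q$ satisfy*
$$|\tilde q-q(D)|\le\alpha_q\le O(\Lambda^9)\min_{W_D=A+E}\Big(s\big(1+\gamma_2(A)\big)+\sqrt s\,\|E\|_{2\to\infty}\Big).$$

*Proof.* There are at most $\log_2|Q|+1\le\Lambda$ rounds, each of cost at most $(3K^2+1)/\sigma^2$. The total cost is at most $4\Lambda^3/\sigma^2=\rho$. Each step takes polynomial time.

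A round uses at most $2K^2+|Q|$ applications of Lemma 2.2 and at most $K^2N^2$ selection bounds. By the choice of $\beta_0$, they all succeed in all rounds with probability at least $1-\beta$. Assume that they do.

By Lemma 2.2(a), $|\langle\ell_q,Z\rangle|\le\tau\|\ell_q\|\le B_qb_{f_q}$. The residual contributes error at most $B_qb_{f_q}$ as well. Hence $|\tilde q-q(D)|\le\alpha_q$.

By Lemma 4.3,
$$\alpha_q\le4\kappa\sqrt{\tau e_q^2(D)}+16\kappa^2\tau(1+\|\ell_q\|).$$
By Lemma 4.4, the root mean square of $\alpha_q$ over $Q'$ is therefore
$$O\big((\kappa K^{7/2}+\kappa^2K^{5/2})\tau g\big)=O(\Lambda^7\tau g).$$
If $q$ is output in this round, then at least half of the error bars in $Q'$ are at least $\alpha_q$. So $\alpha_q$ is at most $\sqrt2$ times the root mean square. Substituting $\tau=C_0\Lambda^2s$ and the value of $g$ for the best decomposition finishes the proof. ∎

*Proof of Theorem 1.1.* Choose $\rho$ and $\omega$ as in (1). Then $s=\tilde O(\sqrt{\log|\mathcal U|}/\varepsilon)$. Apply Theorem 4.5 with $A=W_D$ and $E=0$. ∎

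**Remark 4.6.** The opposite choice, $A=0$ and $E=W_D$, gives error $\tilde O(s+\sqrt{s|D|})$. This is the private multiplicative weights rate, including its dependence on $\varepsilon$ and $\log|\mathcal U|$.

## 5 Lower Bounds

### 5.1 A Lower Bound for Every Dataset

For a real matrix $A$, let $\operatorname{herdisc}(A)=\max_T\min_{\chi\in\{\pm1\}^T}\|A_T\chi\|_\infty$, where $T$ ranges over sets of columns. Matoušek, Nikolov and Talwar [MNT20] proved that every nonzero $A$ satisfies
$$\gamma_2(A)\le O(\log(2\operatorname{rank}A))\cdot\operatorname{herdisc}(A).\tag{8}$$
The next result combines (8) with the reconstruction argument of Muthukrishnan and Nikolov [MN12]. We include the proof to verify that it uses only subsets of $D$.

**Theorem 5.1.** *Let $\varepsilon\le1$ and $\delta\le\varepsilon/100$. Suppose each record of $D$ occurs at least $t$ times, for an integer $1\le t\le1/\varepsilon$. Then*
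$$\operatorname{opt}_{\varepsilon,\delta}(W,D)=\Omega\big(t\,\gamma_2(W_D)/\log^2(2N)\big).$$

*Proof.* Let $\mathcal M$ have expected error at most $\alpha$ on every subset of $D$. Let $T$ be any nonempty set of distinct records of $D$. Draw $b\in\{0,1\}^T$ uniformly, and let $Y$ be the output of $\mathcal M$ on the dataset with $tb_x$ copies of each $x\in T$. Draw $b'$ independently from the conditional law of $b$ given $Y$, and put $z=b-b'$. The pairs $(b,Y)$ and $(b',Y)$ have the same law, so $\mathbb E\|W_Tz\|_\infty\le2\alpha/t$.

By group privacy, the laws of $Y$ given $b_x=0$ and given $b_x=1$ satisfy the $(1,0.03)$-DP inequalities. Their total variation distance is thus less than $0.7$. Since $b'_x$ is a guess for $b_x$ computed from $Y$, we get $\Pr[z_x\ne0]\ge0.15$.

It follows that $z$ has at least $|T|/20$ nonzero entries with probability at least $0.1$. Also $\|W_Tz\|_\infty\le40\alpha/t$ with probability at least $0.95$. So some $z\in\{0,\pm1\}^T$ has both properties.

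Repeating this on the uncolored records gives a full coloring of $T$ with discrepancy $O(\alpha\log(2N)/t)$. Since $T$ was arbitrary, this bounds the hereditary discrepancy of the matrix of distinct records. Repeating columns does not change $\gamma_2$, so (8) gives the theorem. ∎

### 5.2 The Dependence on the Universe

For the privacy guarantee in Theorem 4.5, the factor $\sqrt{\log|\mathcal U|}$ cannot be improved. This is a standard packing argument.

**Theorem 5.2.** *Let $\mathcal U=\{0,1\}^d$, and let $Q$ consist of the $d$ coordinate queries. Put $\lambda=\sqrt{\ln|\mathcal U|/\rho}$, and suppose $4\le\lambda\le\omega$. For every mechanism of cost $\rho$, there is a dataset with $\gamma_2(W_D)\le1$ on which its maximum error is $\Omega(\lambda)$ with probability at least $1-|\mathcal U|^{-1/2}$.*

*Proof.* Put $t=\lfloor\lambda/4\rfloor$ and $a_0=\ln|\mathcal U|$. The sets $S_x=\{y:\|y-tx\|_\infty<t/2\}$ are disjoint. So some $S_x$ has probability at most $e^{-a_0}$ on the empty dataset.

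For the laws on neighboring datasets, Hölder's inequality gives
$$\mathsf P(S_x)\le e^{\rho\lambda}\,\mathsf P'(S_x)^{\lambda/(\lambda+1)}.$$
Adding one point therefore turns an upper bound $e^{-a}$, with $0\le a\le a_0$, into the upper bound $e^{-a+2a_0/\lambda}$. After adding $t$ copies of $x$, the probability of $S_x$ is at most $e^{-a_0/2}$. This dataset has only one distinct record, so $\gamma_2(W_D)\le1$. ∎

A power of $\log|\mathcal U|$ is also necessary under plain $(\varepsilon,\delta)$-DP. For $\varepsilon=1$ and $\delta=o(1/n)$, the same workload requires error $\Omega(n)$ on some dataset of size $n=\tilde\Theta(\sqrt d)$ [BUV14], while $\gamma_2(W_D)\le\sqrt n$. So the best exponent of $\log|\mathcal U|$ in Theorem 1.1 lies between $1/4$ and $1/2$. We leave its value open.
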